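# Finding cycles of polynomial length in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that finds a cycle of length Ω(L^{1/300}) in every undirected graph whose longest cycle has length L. The same holds for paths. Hence undirected Longest Path and Longest Cycle have O(n^{1−c})-approximation algorithms for an absolute constant c > 0. The best previous guarantees were exp(Ω(√log L)) in general and n^{Ω(1/log log n)} in Hamiltonian graphs.

## 1. Introduction

Suppose an undirected n-vertex graph has a path or cycle of length L. Can a polynomial-time algorithm find one of length L^c, for a fixed c > 0? This has been open even for Hamiltonian graphs. To my knowledge, the best previous guarantees are as follows (see also the account in [9]).

| Graphs | Length found | Source |
|---|---|---|
| all (paths) | Ω(log L) | Alon–Yuster–Zwick [1] |
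| all (paths) | Ω((log L / log log L)²) | Björklund–Husfeldt [2] |
| all | exp(Ω(√(log L / log log L))) | Gabow [10] |
| all | exp(Ω(√log L)) | Gabow–Nie [11] |
| Hamiltonian | n^{Ω(1/log log n)} | Feder–Motwani [7] |
| maximum degree Δ | L^{Ω(1/log Δ)} | Feder–Motwani [7]; see also [5, 8] |

**Theorem.** *There is a deterministic polynomial-time algorithm that, given an undirected graph whose longest cycle has length L, finds a cycle of length Ω(L^{1/300}). The same holds for longest paths, and for longest paths between two given vertices.*

In particular, we find a cycle of length Ω(n^{1/300}) in every Hamiltonian graph, and all three problems have approximation ratio O(n^{299/300}). For directed graphs, no ratio n^{1−ε} is possible unless P = NP [3].

The constants, including the degree of the running time, are very large. The theorem is consistent with the conjecture of Karger, Motwani and Ramkumar [13] that some ratio n^δ is NP-hard to achieve. We do not decide that conjecture.

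**Method.** We adapt the idea of Segal and Verstraete [17], who proved that sufficiently tough graphs have cycles of polynomial length. They join disjoint cycles by many disjoint *transitions*, merge them, and iterate under a power-law invariant. Ma and Zhao [14] showed that merging loses little length when transitions are plentiful.

We have no toughness hypothesis to supply transitions. Instead, we find ears recursively and attach them to a few *host* paths. Many well-connected ears can be merged through transitions. Every other ear has a small separator, so it interferes with little of the optimal cycle. As long as we fail to build a long cycle, the hosts must cut a substantial part of the optimal cycle into ever shorter pieces, which is eventually impossible. This is Section 6. Cutting the optimum with recursively found subgraphs goes back to Gabow [10].

## 2. Conventions and tools

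Graphs have no loops but may have parallel edges. A 3-connected graph is simple and has at least four vertices. "Disjoint" means vertex-disjoint, and N(A) is the set of neighbours of A outside A.

An *X–Y path* meets X only in its first vertex and Y only in its last. A *U-path* has at least one edge and meets U exactly in its two ends.

We allow edge lengths w(e) ∈ {0,1}. The length of a subgraph is the sum of its edge lengths, and circ(G) is the maximum length of a cycle of G.

Besides Menger's theorem and maximum flows, we use three standard results.

**Disjoint paths [16].** For fixed k, the k disjoint paths problem is solvable in polynomial time. By trying all orders and orientations, we can therefore find a path or cycle containing a bounded number of prescribed subpaths, whenever one exists. The same applies to two disjoint paths with prescribed ends.

**Important separators [15, 6].** Given S ⊆ V(H) and c, call a vertex set A *admissible* if it is connected, A ∩ S = ∅, and |N(A)| ≤ c. Each vertex v lies in at most 4^c inclusion-maximal admissible sets. Indeed, after joining a new vertex t to S, their neighbourhoods are distinct important v–t separators of size at most c, and there are at most 4^c of those.

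**Split components [12].** A 2-connected graph G with at least three edges can be represented, in polynomial time, by a tree 𝒯 with a graph, called a *torso*, at each node. Each torso is a triangle, a triple edge, or 3-connected. Each edge of G is a *real* edge of exactly one torso. Each tree edge corresponds to a *virtual* edge shared by its two torsos. Gluing the torsos along the virtual edges, and deleting those edges, gives G.

For an edge e of a torso H, its *gadget* G_e is e itself if e is real. Otherwise it is the subgraph of G beyond the corresponding tree edge. It meets the rest of G only in the ends of e, and G_e + e is 2-connected. For a subgraph J ⊆ H, let Ĵ be obtained by replacing each edge by its gadget.

We *expand* a path or cycle of J by replacing each edge by a path through its gadget. Every path of Ĵ with ends in V(J) is such an expansion. So is every cycle of Ĵ not contained in one gadget. Paths and cycles found in a torso are stored with an expansion, and their length means the length of that expansion.

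For a subtree Π of 𝒯, let G_Π be obtained by gluing its torsos. Its remaining virtual edges are its *boundary edges* and have length 0. Every cycle of G_Π expands to a cycle of G that is at least as long.

## 3. Four lemmas

In this section weights are arbitrary nonnegative numbers. All constructions take polynomial time, with c fixed in Lemma 4.

**Lemma 1.** *Let X and Y be disjoint vertex sets joined by three disjoint paths, and let Z be an X–Y path. We can find two disjoint X–Y paths whose total weight is at least 1/11 of the weight of Z.*

*Proof.* Augmenting from Z gives three disjoint X–Y paths, the *lanes*, whose ends include both ends of Z. The edges of Z off the lanes form subpaths that meet the lanes exactly in their ends. Call these *rungs*. Apply the following moves for as long as possible.

- If a rung has both ends on one lane, reroute that lane through it.
- If two disjoint rungs meet the same two lanes in opposite orders, reroute both lanes through them, exchanging their final parts.

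Each move preserves the set of ends of the lanes. It also lowers the number of lane edges outside Z, since Z contains no cycle.

When no move applies, set aside the at most two rungs containing an end of Z. Each extends within its two lanes to an X–Y path.

The other rungs between a given pair of lanes can be ordered so that their ends are weakly increasing on both lanes. Each vertex is an end of at most two rungs. So the odd-numbered rungs are disjoint and lie on one X–Y path that zigzags between the two lanes. The same holds for the even-numbered rungs.

Thus Z is covered by 3 + 2 + 6 = 11 X–Y paths, each disjoint from some lane. ∎

We obtain a weighted form, with a worse constant, of a theorem of Bondy and Locke [4].

**Corollary.** *In a 3-connected graph, a path of weight at least 15τ > 0 yields a cycle of weight at least τ.*

*Proof.* If an edge has weight at least τ, take a cycle through it. Otherwise let X and Y be the first three and last three vertices of the path. The subpath between them has weight at least 11τ. Apply Lemma 1 and close the two paths through X and Y. ∎

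**Lemma 2.** *Let U be the vertex set of k disjoint paths, the hosts. Given k²h³ disjoint U-paths, we can find a path containing h of them.*

*Proof.* At least h³ of the U-paths join the same pair of hosts. If the two hosts are distinct, the Erdős–Szekeres theorem gives, among any h² of these U-paths, h whose ends occur in the same or in opposite order on the two hosts. A zigzag path contains them all.

Otherwise the U-paths span h³ intervals of one host. Either h of these intervals are disjoint, or h² of them pairwise intersect. In the first case, replace the h intervals by their U-paths. In the second case the intervals share an edge, since their ends are distinct. Deleting that edge from the host reduces to the case of two hosts. ∎

The next lemma is the form of cycle merging from [17, 14] that we need.

**Lemma 3.** *Suppose k host paths and r ≥ k cycles are pairwise disjoint. Suppose each cycle is joined to the union of the hosts by 216r⁷ disjoint paths. We can find a path whose weight is at least 1/(2k) of the total weight of the cycles.*

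*Proof.* Put q = 6r² and b = 2q², so that 216r⁷ = 3r³b. There is one family of disjoint paths to the hosts with 3r²b paths starting on each cycle. To see this, give each cycle a source of capacity 3r²b and each vertex capacity 1. Any cut either contains all the sources or separates some cycle from the hosts, so it has capacity at least 3r³b. Call these paths *links*.

Call the hosts and cycles *members*. A *transition* is a subpath of a link that joins two members and has no internal vertex in a member.

Initially only the hosts are *reached*. While some cycle is unreached, each of its links contains a transition from an unreached cycle to a reached member. At most rb links have been used so far, and there are at most 2r² pairs of members to consider. Since 3r²b − rb ≥ 2r²b, some b unused links give transitions from one unreached cycle to one reached member. These transitions form the *bundle* of that cycle. Declare the cycle reached and these b links used. At the end, all transitions in all bundles are disjoint.

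We may assume the cycles have positive total weight. Put measure 1 on their edges, in proportion to weight. Also put measure 1/b on each end of each bundle transition. The total measure is at most 3r. We absorb the cycles into the hosts in the order they were reached, discarding measure at most 3r/q = 1/(2r) each time.

When the turn of a cycle C comes, at most 1/2 has been discarded. So at least b/2 = q² transitions of its bundle still end on one current host D. Divide q² of them into q groups that are consecutive along D. For some group, the interior of its span on D has at most a 1/q fraction of the measure of D.

That group divides C into q arcs. The interior of one arc has at most a 1/q fraction of the measure of C. Reroute D through the two transitions bounding this arc and through the complementary arc. This discards measure at most 3r/q and keeps the hosts disjoint.

At the end, the k hosts contain at least half the weight of the cycles. ∎

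**Lemma 4.** *Let H have vertex weights of total at most W, and let c, R ≥ 1 be integers. We can find a set S of at most c(c+1)R vertices such that every admissible set has weight at most W/R.*

*Proof.* Put θ = W/(cR). For i = 1, …, c+1, choose a spanning tree in each component of H − S₁ − … − S_{i−1}. Delete a set S_i of at most cR vertices that breaks these trees into subtrees of weight at most θ. For this, repeatedly delete a lowest vertex whose current subtree has weight above θ. Let S be the union of the S_i.

If A is admissible, some S_i misses N(A). The set A lies in one tree of stage i. If that tree misses S_i, its weight is at most θ.

Otherwise, each resulting subtree that meets A has a neighbour in S_i. It is therefore not contained in A, so it contains a vertex of N(A). Hence at most c subtrees meet A. ∎

## 4. The recursive guarantee

Fix

p = 299,  g = 2⁶⁰,  B = g⁷⁰,  φ_d(x) = (x/B^d)^{1/p}.

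We will use the inequality

4·60^p < g³⁰ = B/g⁴⁰.  (1)

An integer R ≥ 2 is fixed during each run. We construct a procedure Cyc(G,d,τ) for integers d ≥ 0, thresholds τ > 0, and graphs with w(G) ≤ R^d.

**Proposition.** *If G has a cycle, Cyc(G,d,τ) returns one of length at least min{τ, φ_d(circ(G))}.*

In the *base case*, τ ≤ 1 or w(G) ≤ 1, it suffices to return any cycle, of positive length if possible. Otherwise d ≥ 1, and Cyc calls itself only with d−1 in place of d, or with the same d and threshold at most τ/2. By induction, we may assume the Proposition for all these calls.

A family of calls made by Cyc(G,d,τ) *costs k rounds* if the lengths of their input graphs sum to at most k·w(G).

**Lemma 5.** *Suppose the longest U-path in G has length ℓ. With one call to Cyc with parameters (d,τ), on a graph of length at most w(G), we can find a U-path of length at least ½ min{τ, φ_d(ℓ)}.*

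*Proof.* Record the edges with both ends in U as candidates, and delete them. Delete every edge that lies on no U-path. Identify U to one vertex and call Cyc. Every remaining U-path has become a cycle.

The output corresponds to a U-path, or to a cycle C meeting U in at most one vertex. In the latter case, take a U-path through an edge of C. Its initial and final segments are disjoint U–C paths. If C contains a vertex u ∈ U and neither segment is u itself, replace one of them by u. Join the two paths by the longer arc of C. ∎

## 5. Passing through two-vertex cuts

Let Π be a subtree of 𝒯 with one or two boundary edges. A *traversal* of Π is a cycle of G_Π containing all its boundary edges.

**Lemma 6.** *If the longest traversal of Π has length ℓ, then 18 rounds with parameters (d,τ) suffice to find a traversal of length at least (1/32) min{τ, φ_d(ℓ)}.*

*Proof.* For one boundary edge, use Lemma 5. For two, consider the path of torsos between them. Each torso H on this path has two distinguished virtual edges e and f. A traversal amounts to an independent choice, in each such H, of a cycle through e and f with its other edges expanded. Since x ↦ min{τ, φ_d(x)} is subadditive, it suffices to treat one torso.

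If e and f are parallel, there is nothing to choose. If they share one vertex z, apply Lemma 5 to their other ends in the expansion of H − z.

So let e = a₁a₂ and f = b₁b₂ be disjoint. Then H is 3-connected. Put J = H − e − f, and call the vertices of T = {a₁,a₂,b₁,b₂} *terminals*. A *pairing* consists of two disjoint paths of J whose ends are the four terminals. We want a long pairing that joins {a₁,a₂} to {b₁,b₂}. Replace the gadget of each edge that lies in no pairing by an edge of length 0.

**Claim A.** *Any pairing yields one of the desired type with at least a quarter of its length.*

Suppose it consists of an a₁–a₂ path P and a b₁–b₂ path P′, with P the longer. Both have at least three vertices, so H has three disjoint paths between V(P) and V(P′). These avoid e and f. The ends of some two of them bound a segment of P with at most half its length. Add those two paths, and delete the segments between their ends on P and on P′.

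**Claim B.** *A cycle of Ĵ yields a pairing with at least a quarter of its length.*

A cycle of positive length inside one gadget yields, by 2-connectivity, a path through that gadget with at least half its length. This extends to a pairing. So consider a cycle C of J. We cover its edges of positive length by at most four pairings.

If there are four disjoint T–C paths, the two choices of alternate arcs of C suffice. Otherwise take three such paths L₁, L₂, L₃, with L_i running from a terminal t_i to c_i ∈ V(C). The fourth terminal t₄ lies outside Q = C ∪ L₁ ∪ L₂ ∪ L₃. It has a fan of three paths to Q in H, at least two of which lie in J.

If one of these two ends in L_i − c_i, pair t₄ with t_i. The other two terminals can then be joined through either arc of C.

Otherwise, since there are no four disjoint T–C paths, we may assume the two fan paths end at c₁ and c₂. The vertices c_i divide C into three arcs. Pairing t₄ with t₁ lets the other path use the arc c₂c₃. Pairing t₄ with t₂ lets it use c₁c₃.

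It remains to cover the arc I from c₁ to c₂. If I is one edge, it has length 0 or lies in a pairing. Otherwise take a shortest path in H − {c₁,c₂} from the interior of I to the rest of Q or the two fan paths. Let z be its first vertex. Only its last vertex can be a terminal, so it lies in J.

This path cannot end on a fan path, on L₁ or on L₂, since each would give four disjoint T–C paths. So it ends in L₃ ∪ (C − V(I)), and we can route t₃ to z. Continue along I to c₁ and then to t₁, and pair t₄ with t₂. This pairing and the symmetric one cover I. Claim B follows.

**The calls.** Fix t ∈ T. Every set A with A ∩ T = {t} has |N_J(A)| ≥ 2, by 3-connectivity of H. By submodularity, the sets for which equality holds are closed under union. Let A_t be their union, possibly empty. We produce three kinds of candidate pairings.

1. Apply Lemma 5 to the ends of each gadget of J, and extend each result to a pairing if possible.
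2. Call Cyc on Ĵ and apply Claim B.
3. For each t, each nonempty Z ⊆ N_J(A_t) and each z ∈ Z, use Lemma 5 to find a t–z path in the expansion of J[A_t ∪ Z]. Extend it to a pairing if possible.

This costs at most 1 + 1 + 16 rounds.

**Analysis.** Let P, P′ be an optimal pairing of the desired type, with its expansion. Let P be the longer path, running from t to t′.

The *leg* at t is the initial segment of P ending just after its last vertex in A_t. It is trivial if A_t is empty. Since A_t has only two neighbours and t′ ∉ A_t, a nontrivial leg lies in A_t ∪ N_J(A_t), and P′ avoids A_t. So any path with the same ends, using only vertices of A_t and of the leg, can replace the leg. One call of kind 3 searches exactly these paths. The same holds at t′.

Let K be the component of J − V(P) containing P′. Since J is connected, we can let u and v be the first and last vertices of P with a neighbour in K. If u ≠ v, then P[u,v] lies on a cycle of J.

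Let z be the third vertex of P outside A_t. If z does not exist or does not precede u, then P[t,u] is covered by the leg and two edges. Otherwise P[t,z] is so covered, and we put

X = V(P[t,z]),  Y = V(P[u,t′]) ∪ V(K).

There are three disjoint X–Y paths in J. For suppose a set W of at most two vertices separates X from Y. Let A be the set of vertices reachable from X∖W in J − W. It is nonempty and contains no terminal other than t. By 3-connectivity of H it contains t, so A ⊆ A_t. But then the three vertices of X∖A_t all lie in W, a contradiction.

Both X and Y are connected, so Lemma 1 gives a cycle of Ĵ with at least 1/11 of the length of P[z,u]. The same argument applies to P[v,t′].

Thus P is covered by two legs, four edges of J, and subpaths of total length at most 23·circ(Ĵ). Since P has length at least ℓ/2, a leg, an edge or a cycle has length at least ℓ/58. Some candidate therefore has length at least

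¼ min{τ, φ_d(ℓ/58)} ≥ ⅛ min{τ, φ_d(ℓ)}.

Claim A finishes the proof. ∎

## 6. Searching a 3-connected torso

Fix a non-base call Cyc(G,d,τ) and a 3-connected torso H of a block of G. We *succeed* if we find a cycle of length at least τ. By the Corollary, a path in H of length at least 15τ is enough.

For h ≥ g, put F(h) = B^d(30τ/h)^p.

**Lemma 7 (refinement).** *Let h ≥ g be an integer, and let U be the vertex set of at most h disjoint host paths in H. Using h¹⁸ rounds with parameters (d, 30τ/h), we either succeed or find:*

- *at most h⁷ disjoint paths, with vertex set U′ ⊇ U, and*
- *a set Y of at most h³³ vertices,*

*with the following property.*

(∗) *If a U′-path lies in a component of H − Y that meets U, then all its expansions have length less than F(h).*

*Proof.* Put σ = 15τ/h. We find *ears* one at a time, and classify each as thick or thin. Throughout, U′ consists of U and the interiors of the thick ears.

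To find the next ear, delete from H the ends of all previous ears and all vertices of thin ears. Apply Lemma 5, with threshold 2σ, to the expansion of the remaining graph and the remaining vertices of U′. If it gives no path of length at least σ, stop.

Otherwise the path is the next ear. It is *thick* if H has h¹⁵ disjoint paths from its interior to U. If not, it is *thin*, and we record a set of fewer than h¹⁵ vertices separating its interior from U in H.

Also stop on reaching 4h⁶ thick ears or h¹⁷ thin ears. The old hosts and the interiors of the thick ears are at most h + 4h⁶ ≤ h⁷ disjoint paths. These are the new hosts.

*Case 1: there are h¹⁷ thin ears.* They are disjoint U′-paths. Lemma 2, with k ≤ h⁷, gives a path of length at least hσ = 15τ.

*Case 2: there are 4h⁶ thick ears.* Their union has maximum degree at most 3, and degree at most 1 on U. Process these ears in reverse order. In each, select edges so that all its internal vertices have even selected degree. There are two complementary ways to do so, and we take the longer.

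The selected edges have length at least 2h⁶σ. They form disjoint U-paths and cycles avoiding U. Each of these components contains an entire thick ear, namely the latest ear from which it uses an edge.

If a component has length at least hσ, we succeed. Otherwise there are at least 2h⁵ components. If h⁵ of them are U-paths, apply Lemma 2 to the old hosts.

If not, at least r = 2h² components are cycles. Each has length at least σ and is joined to U by h¹⁵ ≥ 216r⁷ disjoint paths. Lemma 3 gives a path of length at least rσ/(2h) = 15τ.

*Case 3: the search for an ear failed.* Let Y consist of the ends of all ears and all recorded separators. Then

|Y| ≤ 2(4h⁶ + h¹⁷) + h³² ≤ h³³.

A component of H − Y that meets U contains no end of an ear and no vertex of a thin ear. So any U′-path in it was available to the failed search. If it has an expansion of length ℓ, Lemma 5 gives φ_d(ℓ) < 2σ, that is, ℓ < F(h). ∎

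**The torso search.** Put c = 100g³³. Assign each gadget's length w(G_e) to one end of e, and apply Lemma 4 with W = w(G) to obtain S. Call the maximal admissible sets *regions*. They can be listed in polynomial time by trying all neighbourhoods of size at most c.

(a) For each region A, join two new vertices to all of A by edges of length 0. Use Lemma 5, with parameters (d−1, 30τ), to find a path between them through the expansion of H[A]. These calls are legitimate by Lemma 4, and together they cost at most 4^c rounds.

(b) For each c-element set S′ ⊆ S, look for a path D containing c vertices that are joined to S′ by c disjoint paths. This can be done by trying all sets of c vertices. If such a D exists, keep just one. Starting with the single host D, apply Lemma 7 successively with

h₁ = g,  h_{i+1} = h_i⁷.

Stop on success, or after the first application with F(h_i) ≤ 1.

**Lemma 8.** *Let M ≥ B^d(τ/2)^p. Suppose the edges of a cycle C of H carry nonnegative integer masses with total at least M/g³. Suppose the mass of each edge is less than M/g⁴⁰, and is at most the length of some expansion of that edge. Then the torso search succeeds.*

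*Proof.* Give all other edges mass 0, and put m = M/g³⁸. Greedily divide C into 2c arcs, each of mass at least m. Call the ends of these arcs *markers*.

Suppose first that fewer than c vertices separate the markers from S. Some arc avoids these vertices, and hence lies in a region. By (1), φ_{d−1}(m) ≥ 30τ. So (a) finds a path of length at least 15τ.

Otherwise c markers are joined by disjoint paths to a set S′ ⊆ S. These markers lie on a path, so (b) finds a path D for this S′. Concatenating the two path systems to S′ gives c walks from markers to D, with each vertex on at most two walks. By Menger's theorem there are c/2 disjoint paths from markers to D. Call them *links*.

Assume the refinements starting from D never succeed. Write U₀ = V(D), and let U_i, Y_i be the output of the i-th refinement. The hypothesis on M gives

F(h_i) ≤ (60/h_i)^p M.  (2)

**The first refinement cuts up a substantial part of C.** At least 49g³³ links avoid Y₁. The vertices of C − Y₁ are covered by at most g³³ of its subpaths. So one such subpath P contains markers x₁, …, x₁₆, in this order, whose links avoid Y₁. The path P and these links lie in a component of H − Y₁ that meets U₀.

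We claim that P[x₁,x₈] meets U₁. Suppose not, and truncate the links of x₁, …, x₈ at their first vertices in U₁. Follow one of them from its last vertex z on P[x₁,x₈] to U₁. Reversing the order of x₁, …, x₈ if necessary, assume z does not precede x₄.

Put X = V(P[x₁,x₃]). Then P[x₃,z], followed by this last part of the link, is an X–U₁ path of mass at least m. The links of x₁, x₂, x₃ contain three disjoint X–U₁ paths.

Apply Lemma 1 inside the union of P[x₁,x₈] and the eight links, and join the two resulting paths through X. This gives a U₁-path of mass at least m/11. By (1) and (2), m/11 > F(h₁), which contradicts (∗).

Likewise P[x₉,x₁₆] meets U₁. Hence P has a subpath of mass at least m with both ends in U₁. Split it at U₁ into *segments*. By (∗), each segment has mass less than F(h₁).

**Later refinements cut it further.** Suppose we have edge-disjoint segments of C, each a U_i-path of mass less than F(h_i). Discard those that meet Y_{i+1}. There are at most 2h_{i+1}³³ = 2h_i²³¹ of them.

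Each remaining segment lies in a component of H − Y_{i+1} that meets U_i. Split it at U_{i+1}. By (∗), the new segments have mass less than F(h_{i+1}).

By (1) and (2), the total mass discarded over all refinements is at most

Σ_i 2h_i²³¹ (60/h_i)²⁹⁹ M ≤ 4·60²⁹⁹ g^{−68} M < m.

So a segment of positive mass survives the last refinement. Its mass is an integer less than F(h_i) ≤ 1, a contradiction. ∎

## 7. The procedure

In a non-base call, treat each block of G with at least three edges as follows. Root its tree 𝒯, and weight each node by the length of its real edges. As in Lemma 4, mark at most R nodes so that every remaining component has weight at most w(G)/R. Also mark the root, and close the marked set under lowest common ancestors. At most 2R+1 nodes are marked.

Call the components formed by the unmarked nodes *pieces*. Contract each piece to one node, obtaining a tree 𝒯′. A piece has at most one child in 𝒯′.

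An edge of 𝒯′ is *principal* if there is a marked node below it. There are O(R) principal edges. A *part* is a subtree of 𝒯 with one or two boundary edges, all principal. There are O(R²) parts.

Cyc(G,d,τ) returns the longest cycle produced by the following steps.

1. Call Cyc(G,d,τ/2).
2. For each piece Π, call Cyc(G_Π,d−1,τ) and expand the result.
3. Run the torso search on each marked 3-connected torso.
4. For each part, find a traversal by Lemma 6 with parameters (d,τ/2). For every g pairwise disjoint parts, look for a cycle of G containing the real edges of their traversals. This prescribes at most 2g paths, so it takes polynomial time.

*Proof of the Proposition.* Let C be a longest cycle, of length M. If M ≤ B^d(τ/2)^p, step 1 suffices. So assume M > B^d(τ/2)^p, which implies M > g⁴⁰. We show that a cycle of length at least τ is found.

Work in the block containing C. The *mass* of a node of 𝒯′ is the length of the edges of C in its torsos. If a piece has mass at least M/g⁴⁰, step 2 succeeds by (1). Assume no piece does.

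Call a node *heavy* if it and its descendants have total mass at least M/g⁴⁰. The *load* of a heavy node is its own mass plus the mass of the subtrees rooted at its non-heavy children. The loads sum to M. A heavy piece has a marked child and has load less than 2M/g⁴⁰. In particular, all edges between heavy nodes are principal.

Suppose a marked node has load at least M/g³. Give an edge e of its torso mass w(C ∩ G_e) if e is real or leads to a non-heavy child. Give the other edges mass 0. Each edge has mass less than M/g⁴⁰, so more than three edges have positive mass. Hence the torso is 3-connected, and C is an expansion of one of its cycles. By Lemma 8, step 3 succeeds.

We may therefore assume that all loads are less than M/g³. We find g disjoint parts, each of mass at least M/g⁴⁰, such that C has edges on both sides of each of their boundary edges.

If the tree of heavy nodes has at least g leaves, take the full subtrees of 𝒯′ rooted at g of them.

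Otherwise, delete from the tree of heavy nodes its root, its leaves, and its nodes with at least two heavy children. This deletes at most 2g nodes and leaves at most 2g paths, of total load at least 2M/3. One of these paths has load at least M/(3g). Cut from it g+1 disjoint subpaths, each of load at least M/g³, and discard the topmost. Each remaining subpath, together with the subtrees at its non-heavy children, is a part as required.

The cycle C induces a traversal of each of the g parts. So step 4 finds, for each, a traversal of length at least

(1/32) min{τ/2, φ_d(M/g⁴⁰)} ≥ τ g^{−40/299}/64 ≥ τ/g.

Gluing cycles along virtual edges gives a cycle. Hence replacing the traversals induced by C with those found gives a cycle of G. Step 4 therefore finds a cycle of length at least τ. ∎

## 8. Running time and proof of the Theorem

The recursive calls made directly by a non-base call are of three kinds. All implied constants below are absolute.

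| Parameters | Rounds |
|---|---|
| d, threshold τ/2 | R^{O(1)} |
| d−1, threshold at most 30τ | R^{O(1)} |
| d, threshold 30τ/h_i | R^{O(1)} h_i¹⁸ for each i |

Here we use that the torso search keeps only one path D for each of the R^{O(1)} sets S′.

Put Φ = 6d + log₂τ. The first two kinds of call lower Φ by at least 1. The third lowers it by log₂(h_i/30) ≥ 1 + ½ log₂h_i.

For a sufficiently large constant a, we claim that the input lengths of all non-base calls in the recursion sum to at most w(G)R^{aΦ}. By induction, the descendants of a non-base call contribute at most

w(G) R^{aΦ} · R^{O(1)−a} (1 + Σ_i h_i^{18−a/2}) ≤ ½ w(G) R^{aΦ}.

The call itself contributes w(G) ≤ ½ w(G)R^{aΦ}, which proves the claim. Every non-base call has input length at least 2, so this also bounds the number of such calls.

Now let the input graph have N ≥ 2 edges. For each d = 1, …, ⌈log₂N⌉, run Cyc(G,d,B^d) with R = ⌈N^{1/d}⌉. Return the longest cycle found.

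Since R^d ≤ 2N² and Φ = O(d), each run makes polynomially many non-base calls. The recursion has depth O(d), and each level adds at most two vertices and their incident edges. So all graphs have polynomial size. All thresholds are at most (30B)^d, and every h_i used at threshold τ is at most max{g, (30τB^{d/p})⁷}. Both bounds are polynomial in N. Hence each non-base call, together with its base-case children, takes polynomial time.

Let L = circ(G). If L < B³⁰⁰, any cycle of positive length has length at least L^{1/300}/B. Otherwise choose d with

B^{300d} ≤ L < B^{300(d+1)}.

Then φ_d(L) ≥ B^d. By the Proposition, the run for this d returns a cycle of length at least B^d > L^{1/300}/B.

All of this holds with edge lengths in {0,1}. The reduction in Lemma 5, with U = {s,t}, therefore gives the result for s–t paths, losing a factor of 2. Joining two new vertices s and t to every vertex by edges of length 0 gives it for longest paths. ∎
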